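\documentclass[11pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{assum}{Assumption}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\allowdisplaybreaks

\begin{document}

\title{Double auctions with many goods converge to efficiency\\ at the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A double auction collects bids and asks and executes trades at market-clearing prices. When a single good is traded among order $n$ participants, strategic bidding is known to destroy only a fraction $O(1/n^2)$ of the gains from trade. We prove that the same rate holds for any fixed number of heterogeneous goods, with unit-demand buyers whose private values are multidimensional. The bound applies to every Bayes--Nash equilibrium in which each good is traded with positive probability. It requires no symmetry or monotonicity of strategies, no restriction on overbidding, and no exogenous noise in supply or participation. We also prove that no incentive compatible, individually rational mechanism attains a better rate without a subsidy.
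\end{abstract}

\section{Introduction}\label{sec:intro}

In an assignment market \citep{ShSh71} with $K$ goods, there are $n$ buyers, each of whom wants at most one unit of one good, and $m_k$ sellers who each own one unit of good $k$. Trader $i$ ends up with an alternative $x_i$ from a menu $A_i$, which is $\{0,1,\dots,K\}$ for a buyer and $\{0,k\}$ for a seller of good $k$. The alternative $0$ means holding nothing. The trader has private values $v_i(y)$ for $y\in A_i$, with $v_i(0)=0$; we call a seller's value for her own unit her \textit{cost}. The \textit{double auction} asks each trader for a report $b_i$ of these values and solves
\begin{equation}\label{eq:obj}
\max_{x}\ \sum_i b_i(x_i)
\end{equation}
subject to
\begin{align}
\#\{i: x_i=k\} &= m_k, \qquad k=1,\dots,K,\label{eq:supply}\\
x_i&\in A_i, \qquad \text{for all } i.\label{eq:menu}
\end{align}
All trades then take place at market-clearing prices, that is, at optimal dual variables for (\ref{eq:supply}).

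This mechanism balances its budget and needs no knowledge of the distribution of values. However, traders can move prices by misreporting, and some gains from trade are lost as a result. Already with one buyer and one seller, such losses are unavoidable \citep{MySa83}. The basic question is how quickly they disappear as the market grows, since this determines how large a market must be before price-taking becomes a good description of it.

For one good, the answer is classical. Building on \cite{SaWi89}, \cite{RuSaWi94} proved that symmetric equilibria with trade lose a fraction $O(1/n^2)$ of the gains from trade when values are i.i.d.\ on each side. This rate cannot be improved by any mechanism \citep{SaWi02,Ta05}. \cite{CrSw06} allowed asymmetry, multiple units and some dependence, and obtained the rate $O(1/n^{2-\alpha})$, for every $\alpha>0$, in all nontrivial equilibria.

Many markets, however, trade several substitutes at once. Consider an exchange for freight capacity with $K$ departure dates. Each carrier offers a slot on one date, and each shipper needs one slot and has a different value for every date. A shipper can lower the price of his preferred date by understating its value, but also by \textit{overstating} the value of another date. Overbidding thus serves a strategic purpose, and the markets for different dates cannot be analyzed separately. There is also no natural ordering of types or bids, on which the single-good theory relies.

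Much less is known in this setting. Incentives to misreport vanish in large economies under various conditions \citep{RoPo76,JaMa97,AzBu19}, but these results do not give the rate of the equilibrium welfare loss. For one-sided Walrasian auctions, \cite{BaLuNiPa14} give constant-factor guarantees, and \cite{CoTa16} prove asymptotic efficiency when supply is random. \cite{FeImLuRoSy16} obtain a relative loss of $O(1/\sqrt n)$ for simultaneous uniform-price auctions when bidders are absent at random. For two-sided markets, \cite{SeHaAu18} design a different, truthful mechanism with relative loss $O(\log n/\sqrt n)$. These four papers allow more general valuations than we do, but none approaches the quadratic rate. Recently, \cite{ZaYa26} studied another source of loss in multi-good double auctions, namely the inability to recombine bundles. To our knowledge, whether the rate of \cite{RuSaWi94} holds for (\ref{eq:obj})--(\ref{eq:menu}) has remained open even for $K=2$.

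We prove that it holds for every $K$. Section \ref{sec:intimpact} describes the technique, and Section \ref{sec:intmain} summarizes the results.

\subsection{Price impact and local strong convexity}\label{sec:intimpact}

Let $\Delta$ measure how far individual traders can move the prices. We show that the expected total loss in equilibrium is $O(n\E\Delta^2+1/n)$. The task is therefore to prove that $\Delta$ has order $1/n$.

This is the order one expects from truthful reports. The large-market limit of (\ref{eq:obj})--(\ref{eq:menu}) is a semidiscrete optimal transport problem, and its dual objective is locally strongly convex when values have a density bounded below. We establish this curvature with the technique of \citet[Lemma 4.1]{ZhRy23}, which restricts attention to types that are nearly indifferent between two alternatives and far from choosing any other.

The difficulty is that prices are set by the \textit{reports}, whose distribution is an unknown equilibrium object and may have atoms and gaps. Small loss transfers curvature from values to reports, and curvature of the reports gives small loss, but these two statements alone are circular. We break the circle with a coupling. We redraw the reports of a few sellers in each of $2M$ steps, where $M$ is a large constant. This barely changes the law of the market, and it pushes all prices in the same direction. The squared total price change is then at least of order $M\E\Delta^2$. On the other hand, both ends of the coupling are typical equilibrium outcomes, so curvature bounds the same quantity by a constant multiple of $\E\Delta^2+M^2/n^2$. Comparing the two estimates gives $\E\Delta^2=O(1/n^2)$.

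The principle that aggregate randomness limits individual influence is central to \cite{Sw01} and \cite{CrSw06}, and \cite{CoTa16} use it to average price changes over neighboring supply levels. In our setting the randomness has to be extracted from the equilibrium itself, and it is the combination with curvature that gives the exact order.

\subsection{Main contribution: the optimal rate in every equilibrium}\label{sec:intmain}

A double auction always has an equilibrium without trade, in which buyers bid the lowest possible amount and sellers ask the highest. More generally, the market for any one good can shut down. We prove that this is the only way in which a large double auction can fail. In every equilibrium, each good is either never traded or traded in volume proportional to $n$. Relative to the efficient allocation of the goods that are traded, the expected total loss is $O(1/n)$. When all goods are traded, this is a fraction $O(1/n^2)$ of the gains from trade, and only a bounded number of traders, on average, receive the wrong alternative.

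Two further results complete the picture. Equilibria in which all goods are traded exist on every sufficiently fine finite grid of bids. Moreover, in every large market satisfying our assumptions, any incentive compatible and individually rational mechanism without a deficit loses $\Omega(1/n)$. Up to a constant factor, the double auction therefore performs as well as a mechanism tailored to the distributions.

\subsection{Organization of the paper}

Section \ref{sec:prelim} defines the auction and collects facts about allocations and prices. Section \ref{sec:results} states our assumptions and theorems. Section \ref{sec:volume} analyzes trading volume, and Section \ref{sec:impact} analyzes price impact and proves the rate. Section \ref{sec:conc} concludes. The Appendix contains two probabilistic lemmas and the remaining proofs, including that of the lower bound.

\section{The double auction: preliminaries}\label{sec:prelim}

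Let $B$ be the set of buyers, $S_k$ the set of sellers of good $k$, and $N$ the total number of traders, who are numbered $1,\dots,N$. The endowment $e_i$ equals $0$ for $i\in B$ and $k$ for $i\in S_k$. Values and reports for goods lie in $[0,1]$, and $b_i(0)=0$. A seller's report is her \textit{ask}. An allocation is \textit{feasible} if it satisfies (\ref{eq:supply})--(\ref{eq:menu}). Its \textit{volume} $T_k$ is the number of sellers of $k$ who sell (have $x_i=0$), which equals the number of buyers who hold $k$.

Ties in (\ref{eq:obj}) are resolved by lottery numbers and then by priority. Trader $i$ is given numbers $w_i(y)$, $y\in A_i$, which no trader observes. The vectors $w_i$ are independent of each other and of everything else, and their laws are arbitrary ($w_i\equiv0$ is allowed). The auction chooses the feasible allocation whose \textit{score}
\[
\sum_i\left(b_i(x_i),\ w_i(x_i),\ (K+1)^{-i}x_i\right)
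\]
is largest in the lexicographic order. Distinct allocations have distinct scores.

Given two feasible allocations $x$ and $x'$, draw an edge from $x_i$ to $x_i'$ for each trader with $x_i\neq x_i'$. The resulting multigraph on $\{0,\dots,K\}$ has equal in-degree and out-degree at each vertex. It therefore splits into simple \textit{cycles}, each with at most $K+1$ traders. Switching the traders of one cycle, in either allocation, preserves feasibility.

\begin{lem}\label{lem:sens}
Change the report and lottery numbers of one trader $i$, and let $x,x'$ be the chosen allocations before and after. Then $x$ and $x'$ differ for at most $K+1$ traders, and each volume changes by at most one. If $x_i=x_i'$, then $x=x'$.
\end{lem}

\pf Suppose that some cycle does not involve $i$. Switching it in $x$ lowers the old score, so switching it back in $x'$ raises the new score, which is impossible. Thus there is at most one cycle, and it involves $i$. A simple cycle enters and leaves each good at most once.\qed

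\medskip
For a price vector $p\in\mathbb{R}^K$ we set $p_0=0$. A report $b_i$ \textit{demands} $y$ at $p$ if $y$ maximizes $b_i(y)-p_y$ over $A_i$. We say that $p$ \textit{supports} $x$ if each $b_i$ demands $x_i$, that is,
\begin{equation}\label{eq:support}
p_{x_i}-p_y\le b_i(x_i)-b_i(y),\qquad \text{for all } i \text{ and } y\in A_i\setminus\{x_i\}.
\end{equation}
By linear programming duality, a feasible allocation solves (\ref{eq:obj}) if and only if some price vector supports it, and all solutions have the same supporting prices \citep{ShSh71}.

Let $\cP(b)$ be the set of supporting prices in $[0,1]^K$. It is nonempty: the price of a traded good lies between an ask and a bid, while the price of an untraded good is at most $1$ and can be raised to $0$ if it is negative. By (\ref{eq:support}), $\cP(b)$ is compact, convex, and closed under coordinatewise minima and maxima. Let $p^-(b)$ and $p^+(b)$ be its least and greatest elements. As in the single-good literature, the auction uses the price
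\[
p(b)=(1-\kappa)p^-(b)+\kappa p^+(b)
\]
for a fixed weight $\kappa$. We take $\kappa\in[0,1)$ and comment on $\kappa=1$ in Section \ref{sec:conc}.

We will repeatedly use the following consequence of revealed preference. It is the unit-demand case of the demand flow property used by \cite{SeHaAu18}.

\begin{lem}\label{lem:rp}
If a report demands $y$ at $p$ and $z$ at $q$, then $q_z-p_z\le q_y-p_y$. In particular, with $J=\{k:q_k>p_k\}$, if $z\in J$ then $y\in J$.
\end{lem}

\pf Add the inequalities $b_i(y)-p_y\ge b_i(z)-p_z$ and $b_i(z)-q_z\ge b_i(y)-q_y$.\qed

\medskip
Next, we define price impact. Let $Q_i(b)$ be the set of $q\in[0,1]^K$ for which there is a feasible allocation $\tilde x$ such that $b_j$ demands $\tilde x_j$ at $q$ for all $j\neq i$. This set does not depend on $b_i$, and it contains every price that trader $i$ can bring about. Let $Q(b)=\bigcup_i Q_i(b)$. For a set $F$ of goods, write $|q|_F=\max_{k\in F}|q_k|$, with $|q|_\emptyset=0$, and let $\Delta_F(b)$ be the diameter of $Q(b)$ with respect to $|\cdot|_F$.

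Finally, the payoff of trader $i$ from alternative $y$ at prices $p$ is
\[
u_i(y,p)=\left(v_i(y)-p_y\right)-\left(v_i(e_i)-p_{e_i}\right).
\]
The \textit{gains from trade} of a feasible allocation are $W(x)=\sum_i(v_i(x_i)-v_i(e_i))$. They equal $\sum_iu_i(x_i,p)$ for every $p$. Let $W^*$ be their maximum, and let $W_F^*$ be their maximum over allocations that trade only goods in $F$. For a buyer, or a seller of a good in $F$, define
\[
V_i^F(p)=\max\left\{u_i(y,p): y\in A_i\cap(F\cup\{0\})\right\}.
\]
This function is convex and $1$-Lipschitz with respect to $|\cdot|_F$. Summing over these traders gives the weak duality bound
\begin{equation}\label{eq:weak}
W_F^*\le\sum_iV_i^F(p),\qquad\text{for every } p.
\end{equation}

\section{Assumptions and main results}\label{sec:results}

Every bid and ask is chosen from a closed set $G\subseteq[0,1]$ containing $0$ and $1$, such as the whole interval or a finite grid. We write $\lfloor a\rfloor$ for the largest element of $G$ not exceeding $a$. The following is assumed throughout.

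\begin{assum}\label{a1}
There is a constant $\Lambda\ge1$ such that:
\begin{enumerate}
\item[i)] The types $v_i$ are independent. Each has a density taking values in $[1/\Lambda,\Lambda]$, on $[0,1]^K$ for a buyer and on $[0,1]$ for a seller.
\item[ii)] For every good $k$, $n/\Lambda\le m_k\le\Lambda n$.
\item[iii)] For every $a\in[0,1]$, $\lfloor a\rfloor\ge a-1/n$.
\end{enumerate}
\end{assum}

The densities may differ between traders and need not be continuous, and one buyer's values for different goods may be dependent. An \textit{equilibrium} is a Bayes--Nash equilibrium in possibly mixed strategies: with probability one, each report maximizes the trader's expected payoff given his or her type. We write $x$, $p$ and $T_k$ for the random equilibrium outcome. A good is \textit{open} if $\Prob(T_k\ge1)>0$, and $\cK$ denotes the set of open goods. All constants in this section depend only on $K$, $\Lambda$ and $\kappa$.

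\subsection{Trading volume}

A good may be open with an arbitrarily small probability of trade, as far as the definition is concerned. Our first result shows that this does not happen in equilibrium.

\begin{thm}\label{thm:volume}
There exist $\gamma>0$ and $n_0$ such that, for $n\ge n_0$ and in every equilibrium, each open good satisfies $\E T_k\ge\gamma n$.
\end{thm}

For one good, the fact that any trade at all forces a large volume goes back to \cite{CrSw06}. With several goods, a buyer who pursues a rare opportunity in one market may affect his outcome in the others, and the proof has to control this interaction. Since the proof is robust to perturbations of the game, it also yields existence.

\begin{prop}\label{prop:exist}
If $n\ge n_0$ and $G$ is finite, there is an equilibrium in which every good is open.
\end{prop}

\subsection{Rate of convergence}

We now state the main result.

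\begin{thm}\label{thm:rate}
There exists $C>0$ such that, for every $n$ and in every equilibrium,
\[
\E\left(W_\cK^*-W(x)\right)\le\frac Cn,\qquad \E\left(\Delta_\cK(b)^2\right)\le\frac{C}{n^2}.
\]
\end{thm}

Let $x^*$ denote the efficient allocation, which is almost surely unique.

\begin{corol}\label{cor:main}
There exists $C>0$ such that every equilibrium in which all goods are open satisfies
\[
\frac{\E\left(W^*-W(x)\right)}{\E W^*}\le\frac{C}{n^2},\qquad \E\,\#\{i:x_i\neq x_i^*\}\le C.
\]
\end{corol}

To see that the rate is the best possible, consider any direct mechanism, which maps types to a possibly random feasible allocation and to payments. We call it \textit{admissible} if truthful reporting is optimal for every type when the others are truthful, every type has a nonnegative expected payoff, and the expected sum of payments to the mechanism is nonnegative. The mechanism may depend on the densities.

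\begin{thm}\label{thm:lower}
There exist $c>0$ and $n_1$ such that, for $n\ge n_1$, the allocation $x$ of every admissible mechanism satisfies $\E\left(W^*-W(x)\right)\ge c/n$.
\end{thm}

By the revelation principle, Theorem \ref{thm:lower} applies to the double auction itself. Every equilibrium with all goods open thus has a loss of exact order $1/n$.

\section{Trading volume: technical analysis}\label{sec:volume}

We first fix conventions for all proofs. The letters $c$ and $C$ denote positive constants that depend only on $K,\Lambda,\kappa$ and may change between occurrences. Lemmas about the auction are asserted for large $n$. A quantity is \textit{negligible}, written $\nu_n$, if it is at most $e^{-c'n}$ for large $n$. Both $c'>0$ and the meaning of ``large'' may also depend on auxiliary parameters fixed earlier in an argument. They never depend on the densities, the lotteries, $G$, or the equilibrium.

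Let $\omega_i=(v_i,b_i,w_i)$ be the \textit{data} of trader $i$; these are independent. Recall that a function of $N$ independent variables, which changes by at most $D$ when one variable is changed, deviates from its mean by more than $s$ with probability at most $2\exp(-2s^2/(ND^2))$ \citep{Mc89}. We refer to this as \textit{concentration}. By Lemma \ref{lem:sens}, it applies to $T_k$.

To prepare for Proposition \ref{prop:exist}, this section treats a slightly more general game. Independently with probability $\rho\in[0,\frac12]$, each trader is \textit{sincere} and reports $\lfloor v_i(y)\rfloor$ for all $y$. Otherwise the trader is \textit{strategic} and plays a best response. This status is included in $\omega_i$, and $\rho=0$ gives the original auction.

The plan is to show that $\E T_k$ is at least of order $n\Prob(T_k\ge1)$, because many traders can claim a share of any opportunity to trade. A product-measure inequality then shows that the probability of trade cannot be small.

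\subsection{Properties of equilibria}

We begin by showing that sellers essentially never trade at a loss.

\begin{lem}\label{lem:noloss}
Almost surely, every $i\in S_k$ who sells has $v_i(k)\le p_k+1/n$. Consequently, if $\E T_k\ge\gamma'n$ for a fixed $\gamma'>0$, then $\Prob\left(p_k<\gamma'/(8\Lambda^2)\right)$ is negligible.
\end{lem}

\pf Let $a'=\lfloor v_i(k)\rfloor$. A seller who sells receives at least her ask, so we need only consider a strategic seller who asks $a<a'$. Fix all other reports and all lotteries, and let $b,b'$ be the profiles with asks $a,a'$. Raising the ask increases only the scores of allocations in which she keeps her unit. Hence, if she sells under $b'$, she also sells under $b$.

If she sells under both, the allocations agree and $\cP(b')=\cP(b)\cap\{p_k\ge a'\}$. Then $p_k^+$ is unchanged and $p_k^-$ does not fall, so $p_k(b')\ge\max\{p_k(b),a'\}$. If she sells only under $b$, then $p_k(b)\le a'$, so her payoff under $b$ is at most zero. Indeed, if $p_k(b)>a'$, then $p(b)$ would be a supporting price for $b'$ at which she demands only $0$.

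Thus $a'$ is always at least as good as $a$, and it is strictly better whenever she sells under $b$ at a price below $a'$. Since $a$ is a best response, that event has probability zero. This proves the first claim.

Now let $\delta=\gamma'/(8\Lambda^2)$. The expected number of sellers of $k$ with cost at most $\delta+1/n$ is at most $\gamma'n/8+\Lambda^2$. By concentration, except with negligible probability their number is smaller than $T_k$, which forces $p_k\ge\delta$.\qed

\medskip
For the next two lemmas, fix a good $k$ and define
\[
L=\left\{p_k^+\le\tfrac12\right\},\qquad H=\left\{p_k^-\ge\tfrac12\right\},\qquad Y=\#\left\{i\in S_k:b_i(k)\le\tfrac12\right\}.
\]
On $L$ there is an opportunity to buy cheaply, and on $H$ an opportunity to sell at a high price. Up to a constant factor, such opportunities are at least as likely as trade.

\begin{lem}\label{lem:gap}
We have $L\subseteq\{Y\ge1\}$ and $\Prob(Y\ge1)+\Prob(T_k\ge1)\le C\,\Prob(L\cup H)$.
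\end{lem}

\pf Suppose that $Y=0$. If good $k$ is traded, its price is at least some ask. If not, its price can be raised to the lowest ask without violating (\ref{eq:support}). In both cases $p_k^+>\frac12$, which proves the inclusion.

The complement of $L\cup H$ is $\Gamma=\{p_k^-<\frac12<p_k^+\}$. On $\Gamma$, a seller of $k$ sells exactly when her ask is at most $\frac12$, so $T_k=Y$. It therefore suffices to bound $\Prob(\Gamma,\,Y\ge1)$.

Fix the data $\omega^\circ$ of all traders outside $S_k$. We claim that $Y$ takes at most one value on $\Gamma$. Suppose that two such profiles $b,b'$ in $\Gamma$, with allocations $x,x'$, had $Y<Y'$. The set $J=\{l:p_l^+(b')>p_l^-(b)\}$ contains $k$. By Lemma \ref{lem:rp}, every $i\notin S_k$ with $x_i'\in J$ has $x_i\in J$. Within $S_k$, strictly more sellers hold $k$ under $x$ than under $x'$. Thus $x$ assigns more traders to $J$ than $x'$ does, contradicting (\ref{eq:supply}).

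On $\Gamma$, we have $p_k\le1-(1-\kappa)/2$. By Lemma \ref{lem:noloss}, almost surely on $\Gamma$ we therefore have $Y=Z$, where $Z$ counts the sellers of $k$ with ask at most $\frac12$ and cost at most $1-(1-\kappa)/4$. The variable $Z$ is independent of $\omega^\circ$. It is a sum of independent Bernoulli variables with means at most $1-\theta$, where $\theta=\min\{\frac15,\frac{1-\kappa}{4\Lambda}\}$. A technical lemma in the Appendix (Lemma \ref{lem:bern}) gives $\Prob(Z=z)\le1-\theta$ for all $z\ge1$.

Hence, for almost every $\omega^\circ$, either $\Prob(\Gamma,\,Y\ge1\mid\omega^\circ)=0$ or $\Prob(L\cup H\mid\omega^\circ)\ge\theta$. It follows that $\Prob(\Gamma,\,Y\ge1)\le\Prob(L\cup H)/\theta$.\qed

\medskip
We now show that opportunities generate volume. Given $\eta\in(0,0.1]$, call a buyer \textit{keen} if he is strategic, $v_i(k)\ge0.9$, and $v_i(l)\le\eta$ for all $l\neq k$. Let $U$ be the number of keen buyers with $x_i=0$.

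\begin{lem}\label{lem:dev}
We have $\E T_k\ge cn\Prob(H)$ and $\E T_k\ge0.1\,\E(U1_L)$.
\end{lem}

\pf For $i\in S_k$, let $E_i$ be the event that $i$ would sell if she asked $\lfloor0.4\rfloor\in[0.3,0.4]$. This event is independent of her type and status. With probability at least $0.1/\Lambda$, she is strategic and has cost at most $0.2$. She can then secure an expected payoff of $0.1\,\Prob(E_i)$, while her actual payoff is at most $1_{\{x_i=0\}}$. Therefore $\Prob(E_i)\le100\Lambda\,\Prob(x_i=0)$.

We claim that $H\cap\{x_i=k\}\subseteq E_i$. On this event her actual ask is at least $\frac12$. If she still kept her unit after lowering it, the allocation would be unchanged. The new price vector would then belong to $\cP(b)$ and have $k$th coordinate at most $0.4$, contradicting $H$. Summing over $i\in S_k$ gives $m_k\Prob(H)-\E T_k\le100\Lambda\,\E T_k$, which proves the first inequality.

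Now let a keen buyer $i$ replace $b_i(k)$ by $\max\{b_i(k),a\}$, where $a=\lfloor0.7\rfloor\in[0.6,0.7]$, leaving his other bids unchanged. Denote the resulting profile and outcome by primes. We claim that
\begin{equation}\label{eq:devgain}
u_i(x_i',p')-u_i(x_i,p)\ge0.1\cdot1_{L\cap\{x_i=0\}}-1_{\{x_i=k\}}.
\end{equation}
If $b_i(k)\ge a$, the left-hand side is zero and $L\cap\{x_i=0\}$ cannot occur. Otherwise, there are three cases.

\textit{Case 1}: $x_i=k$. Then $x_i'=k$ as well. The new payoff is at least $0.9-a>0$, and the old one is at most $1$.

\textit{Case 2}: $x_i\neq k$ and $x_i'=k$. The new payoff is at least $0.2$, and the old one is at most $\eta\le0.1$.

\textit{Case 3}: $x_i\neq k$ and $x_i'\neq k$. Both allocations maximize the same score among those that do not give $k$ to $i$, so $x=x'$. Writing $l=x_i$, we have
\[
\cP(b')=\cP(b)\cap\{p_k-p_l\ge a-b_i(l)\}.
\]
If $l=0$, both payoffs are zero, and $L$ does not occur because $\cP(b')$ is nonempty. If $l\neq0$, we must show that the price of $l$ does not rise. Clearly $p_l^+(b')\le p_l^+(b)$. Take $q\in\cP(b')$, put $s=q_l-p_l^-(b)\ge0$, and define $\tilde q_y=\max\{p_y^-(b),\,q_y-s\}$ for $y=0,\dots,K$. The inequalities (\ref{eq:support}) are preserved by translating all $K+1$ coordinates and by taking maxima. Since $\tilde q_0=0$ and $p^-(b)\le\tilde q\le q$, we get $\tilde q\in\cP(b)$. Moreover, $\tilde q_l=p_l^-(b)$ and $\tilde q_k-\tilde q_l\ge q_k-q_l$. Thus $\tilde q\in\cP(b')$, and $p_l^-(b')\le p_l^-(b)$.

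This proves (\ref{eq:devgain}). The deviation is not profitable, so summing over keen buyers and taking expectations gives $0\ge0.1\,\E(U1_L)-\E T_k$.\qed

\subsection{Proof of Theorem \ref{thm:volume}}

We prove the following claim. For every $\gamma'\in(0,1]$ there is $\gamma''\in(0,\gamma')$ such that, for large $n$, if no good has expected volume in $[\gamma''n,\gamma'n)$, then every open good has expected volume at least $\gamma'n$.

The theorem follows from the claim. Starting from $\gamma_0=1$, iterate the map $\gamma'\mapsto\gamma''$ to obtain $\gamma_0>\dots>\gamma_{K+1}$. One of the $K+1$ intervals $[\gamma_{j+1}n,\gamma_jn)$ contains none of the $K$ expected volumes, so we may take $\gamma=\gamma_K$.

To prove the claim, call a good \textit{thick} if its expected volume is at least $\gamma'n$, and \textit{thin} if it is less than $\gamma''n$. Suppose that every good is of one of these kinds and that $k$ is thin and open. Set
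\[
\delta=\frac{\gamma'}{8\Lambda^2},\qquad\eta=\frac\delta4,\qquad\mu=\frac{\eta^{K-1}}{20\Lambda}.
\]
The expected number $\bar n$ of keen buyers is at least $\mu n$. By Lemma \ref{lem:noloss}, except with negligible probability every keen buyer has
\[
u_i(x_i,p)\le\eta+1_{\{x_i=k\}}-\delta1_{\{x_i\text{ is thick}\}}.
\]
His expected payoff is nonnegative, because he can bid zero for every good. The expected number of keen buyers who hold thick goods is therefore at most $\bar n/4+\gamma''n/\delta+\nu_n$. In expectation, at most $K\gamma''n$ buyers hold thin goods. If $(K+1/\delta)\gamma''\le\mu/8$, we conclude that $\E U\ge\mu n/2$.

By Lemma \ref{lem:sens}, changing one trader's data changes $U$ by at most $K+2$. Thus $U<\mu n/4$ has negligible probability, even conditionally on the data of any one seller. Since $L\subseteq\{Y\ge1\}$,
\[
\Prob\left(L,\ U<\mu n/4\right)\le\nu_n\sum_{i\in S_k}\Prob\left(b_i(k)\le\tfrac12\right)\le\nu_nm_k\Prob(Y\ge1)\le C\nu_nm_k\Prob(L\cup H),
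\]
where the last step uses Lemma \ref{lem:gap}. The second inequality of Lemma \ref{lem:dev} now gives
\[
\E T_k\ge\frac{\mu n}{40}\left(\Prob(L)-C\nu_nm_k\Prob(L\cup H)\right).
\]
Adding the first inequality of that lemma, and applying Lemma \ref{lem:gap} again, we obtain
\[
\E T_k\ge\beta N\,\Prob(T_k\ge1)>0
\]
for some $\beta\in(0,1]$ that depends on $\gamma'$ but not on $\gamma''$. Lemma \ref{lem:finner} in the Appendix then yields $\E T_k\ge\beta'N\ge\beta'n$, with $\beta'>0$ depending only on $\beta$. If we also choose $\gamma''<\beta'$, this contradicts the thinness of $k$.\qed

\section{Price impact: technical analysis}\label{sec:impact}

We return to the original auction ($\rho=0$) and fix an equilibrium. When $F=\cK$, we drop it from the notation $\Delta_F$, $|\cdot|_F$ and $V_i^F$. Section \ref{sec:regret} bounds the loss in terms of price impact, Section \ref{sec:coupling} presents the coupling, and Section \ref{sec:convex} establishes curvature. Section \ref{sec:final} combines the three.

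\subsection{From price impact to welfare}\label{sec:regret}

For a buyer or a seller of an open good, define the \textit{regret} $r_i=V_i(p)-u_i(x_i,p)$, which lies in $[0,2]$ almost surely. Let $R=\sum_i\E r_i$, where the sum is over these traders. By (\ref{eq:weak}),
\begin{equation}\label{eq:lossR}
\E\left(W_\cK^*-W(x)\right)\le R.
\end{equation}
The first part of the next lemma is a crude bound that is linear in the price impact. The second is quadratic, because only a bounded number of traders affect the price at any one time.

\begin{lem}\label{lem:regret}
For every $F\subseteq\cK$ and every buyer $i$,
\begin{equation}\label{eq:crude}
\E\left(V_i^F(p)-u_i(x_i,p)\right)\le\E\Delta_F+\frac1n.
\end{equation}
Furthermore,
\begin{equation}\label{eq:fine}
R\le C\left(n\E\Delta^2+\frac1n\right).
\end{equation}
\end{lem}

\pf Let $i$ be a buyer or a seller of a good in $F$. Consider the deviation $b_i'$ that reports $\lfloor v_i(k)\rfloor$ for goods $k\in F$ and zero for other goods. Denote the resulting profile and outcome by primes. Let $d_i$ be $1/n$ plus the diameter of $Q_i(b)$ with respect to $|\cdot|_F$, and put $D_i=V_i^F(p)-u_i(x_i',p')$. The equilibrium condition gives
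\begin{equation}\label{eq:eqcond}
\E\left(V_i^F(p)-u_i(x_i,p)\right)\le\E D_i.
\end{equation}
Since $b_i'$ demands $x_i'$ at $p'$, we have $u_i(x_i',p')\ge V_i^F(p')-1/n$. Both $p$ and $p'$ lie in $Q_i(b)$, so $D_i\le d_i$. This proves (\ref{eq:crude}).

Now take $F=\cK$. Let $t\in Q_i(b)$ be the price that results if $i$ reports zero. Let $E_i$ be the event that $|u_i(y,t)-u_i(z,t)|\le4d_i$ for two distinct alternatives $y,z\in A_i\cap(\cK\cup\{0\})$. The pair $(t,d_i)$ is independent of $v_i$, so Assumption \ref{a1}(i) gives $\Prob(E_i\mid t,d_i)\le Cd_i$. Hence $\E(D_i1_{E_i})\le C\,\E d_i^2$.

Outside $E_i$, one alternative $y^*$ in this set beats all the others by more than $2d_i$, at every price in $Q_i(b)$. If $i$ is a buyer and $y^*=0$, then $V_i(p)=0\le u_i(x_i',p')$, so $D_i\le0$. In all other cases, $b_i'$ demands only $y^*$ throughout $Q_i(b)$, so $x_i'=y^*$ and $D_i=V_i(p)-V_i(p')$. There are two possibilities.

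If $x_i\neq y^*$, then $r_i\ge2d_i$ almost surely, so $D_i\le r_i/2$.

If $x_i=y^*$, then $x=x'$ by Lemma \ref{lem:sens}. Let $\cP_{-i}$ be the set of prices in $[0,1]^K$ that satisfy (\ref{eq:support}) for all traders other than $i$. Since $\cP_{-i}\subseteq Q_i(b)$, the inequalities of $b_i'$ hold automatically on it, and $\cP(b')=\cP_{-i}$. Thus $p=p'$ and $D_i=0$, unless $\cP(b)\neq\cP_{-i}$. Call a trader \textit{pivotal} if $\cP(b)\neq\cP_{-i}$.

Together with (\ref{eq:eqcond}), these cases give
\[
\E r_i\le C\,\E d_i^2+\tfrac12\E r_i+\E\left(d_i1_{\{i\text{ is pivotal}\}}\right).
\]
The system (\ref{eq:support}) has at most $K(K+1)$ distinct left-hand sides. Keeping one tightest inequality for each leaves its solution set unchanged, so at most $K(K+1)$ traders are pivotal. We sum over $i$ and use $d_i\le\Delta+1/n$ and $2\Delta\le n\Delta^2+1/n$ to obtain (\ref{eq:fine}).\qed

\subsection{A coupling that shifts supply}\label{sec:coupling}

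Call good $k$ \textit{$\varepsilon$-noisy} if
\[
\sum_{i\in S_k}\min\left\{\Prob(x_i=0),\ \Prob(x_i=k)\right\}\ge\varepsilon n.
\]
For such a good, many sellers are uncertain to sell, and this uncertainty can hide a bounded change in supply.

\begin{lem}\label{lem:coupling}
Fix $\varepsilon>0$ and an integer $M\ge1$, and let $F$ be a set of $\varepsilon$-noisy goods. There is a random data profile $\omega'$, defined jointly with $\omega$ and having price $p'$, such that:
\begin{enumerate}
\item[i)] The two profiles differ only in the data of at most $6M$ sellers of each good in $F$. The sellers' data in both profiles, taken together, are independent of the buyers' data.
\item[ii)] The law of $\omega'$ is absolutely continuous with respect to that of $\omega$. For every measurable $f$ with values in $[0,1]$, $\E f(\omega')\le2\,\E f(\omega)+\nu_n$.
\item[iii)] We have $M\,\E\Delta_F^2\le2K^2\,\E|p-p'|_F^2+\nu_n$.
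\end{enumerate}
\end{lem}

\pf \textit{Step 1: a window for the prices.} Fix $k\in F$ and let $\tau=\varepsilon n/16$. Let $Y_<(a)$ and $Y_\le(a)$ count the sellers of $k$ with ask below $a$ and at most $a$, respectively. Define
\[
\ell_k=\inf\{a:\E Y_\le(a)\ge\E T_k-2\tau\},\qquad h_k=\inf\{a:\E Y_\le(a)\ge\E T_k+2\tau\}.
\]
Since $\varepsilon n\le\E T_k\le m_k-\varepsilon n$, we have $0\le\ell_k\le h_k\le1$. Except with negligible probability, $T_k$ and the four counts at $\ell_k$ and $h_k$ are within $\tau/2$ of their means. In that case
\begin{equation}\label{eq:counts}
Y_<(\ell_k)+\tau\le T_k\le Y_\le(\ell_k)+3\tau,\qquad Y_<(h_k)-3\tau\le T_k\le Y_\le(h_k)-\tau.
\end{equation}
We claim that (\ref{eq:counts}) implies
\begin{equation}\label{eq:window}
\ell_k\le q_k\le h_k\qquad\text{for all } q\in Q(b).
\end{equation}
Let $\tilde x$ be a feasible allocation demanded at $q$ by all but one exceptional trader. Suppose that $q_k<\ell_k$. At least $\tau$ sellers with asks at least $\ell_k$ sell under $x$, so $p_k\ge\ell_k$, and $J=\{l:p_l>q_l\}$ contains $k$. Apart from the exceptional trader, these sellers hold $k$ under $\tilde x$, and by Lemma \ref{lem:rp} everyone with $x_i\in J$ has $\tilde x_i\in J$. Thus $\tilde x$ assigns at least $\tau-1>0$ more traders to $J$ than $x$ does, contradicting (\ref{eq:supply}).

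If instead $q_k>h_k$, we use the at least $\tau$ sellers with asks at most $h_k$ who keep their units under $x$. They force $p_k\le h_k$ and demand only $0$ at $q$. The same count with $J=\{l:q_l>p_l\}$, and with $x$ and $\tilde x$ interchanged, gives a contradiction.

\textit{Step 2: fair coins.} If some seller with ask above $\ell_k$ sells, then all sellers with asks at most $\ell_k$ sell. Under (\ref{eq:counts}), at most $3\tau$ sellers therefore sell with an ask above $\ell_k$. Likewise, if some seller with ask below $h_k$ keeps her unit, then only sellers with asks below $h_k$ sell, so at most $3\tau$ sellers keep their units with an ask below $h_k$. Both numbers have mean at most $4\tau$. Setting
\[
\lambda_i=\tfrac12\min\left\{\Prob(b_i(k)\le\ell_k),\ \Prob(b_i(k)\ge h_k)\right\},
\]
we obtain $\sum_{i\in S_k}2\lambda_i\ge\varepsilon n-8\tau=\varepsilon n/2$.

The law of $\omega_i$ can be written as a mixture of three laws: its conditional law given $b_i(k)\le\ell_k$, with weight $\lambda_i$; its conditional law given $b_i(k)\ge h_k$, with weight $\lambda_i$; and a remainder. The remainder is a nonnegative measure because each of the first two terms is at most half the law of $\omega_i$. We generate $\omega_i$ by first drawing the component, and we label the seller \textit{low} or \textit{high} in the first two cases. Except with negligible probability, the number $n_k$ of labeled sellers of $k$ is at least $\varepsilon n/4$. Given the set of labeled sellers, the labels are independent fair coins.

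\textit{Step 3: the chain.} Let $\omega^0=\omega$. To obtain $\omega^{j+1}$ from $\omega^j$, choose three high sellers of each good in $F$ uniformly at random, relabel them low, and redraw their data from the low component. A good with fewer than three high sellers is skipped. We put $\omega'=\omega^{2M}$, so that (i) holds.

Given the labels, all the $\omega^j$ have the same conditional law, and every labeling that can arise has positive probability under $\omega$. This gives absolute continuity. Now condition on the set of labeled sellers. At step $j$, a labeling of $S_k$ with $a$ low labels, where $3j\le a\le n_k-3$, has probability
\[
2^{-n_k}\binom{n_k}{a-3j}\bigg/\binom{n_k}{a}.
\]
Choose $\zeta>0$ small, depending on $M$ and $K$. For $j\le2M$, $n_k\ge\varepsilon n/4$ and $|a-n_k/2|\le\zeta n_k$, the ratio of binomial coefficients lies in $[2^{-1/K},2^{1/K}]$. These conditions on $n_k$ and $a$ fail with negligible probability at every step, including step $0$. Multiplying over the goods in $F$ gives
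\begin{equation}\label{eq:lr}
\E f(\omega^j)\le2\,\E f(\omega)+\nu_n,\qquad\E f(\omega)\le2\,\E f(\omega^j)+\nu_n
\end{equation}
for all $j\le2M$ and all $f$ with values in $[0,1]$. This proves (ii).

\textit{Step 4: monotonicity.} Let $b^j$ and $p^j$ be the reports and price of $\omega^j$. By (\ref{eq:lr}), except with negligible probability, (\ref{eq:window}) holds for all $b^j$ and all $k\in F$, and no good is ever skipped. We work on this event.

Take $q\in Q(b^j)$ and $q'\in Q(b^{j+1})$, with associated feasible allocations $\tilde x$ and $\tilde x'$. We claim that $J=\{l:q_l'>q_l\}$ does not meet $F$. If $k\in J\cap F$, then $\ell_k\le q_k<q_k'\le h_k$. Each of the three redrawn sellers of $k$ therefore demands only $k$ at $q$ under her old report, and only $0$ at $q'$ under her new one.

Consider the sum $\sum_i(1_{\{\tilde x_i\in J\}}-1_{\{\tilde x_i'\in J\}})$, which is zero by (\ref{eq:supply}). If every trader held a demanded alternative, the redrawn sellers of goods in $J$ would each contribute $1$. The other redrawn sellers would contribute $0$, and all remaining terms would be nonnegative by Lemma \ref{lem:rp}. The two exceptions, one in each allocation, lower the sum by at most $2$. The sum is thus at least $1$, a contradiction.

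It follows that every $q\in Q(b^j)$ satisfies $p_k^{j+1}\le q_k\le p_k^{j-1}$ for $k\in F$ and $0<j<2M$. Summing over the $M$ odd values of $j$,
\[
\sum_{j\text{ odd}}\Delta_F(b^j)\le\sum_{k\in F}\left(p_k^0-p_k^{2M}\right)\le K|p-p'|_F.
\]
Hence $\sum_{j\text{ odd}}\Delta_F(b^j)^2\le K^2|p-p'|_F^2$. Taking expectations and using the second inequality in (\ref{eq:lr}) proves (iii).\qed

\medskip
We next show that the coupling applies to all open goods. If the sellers of a good behaved almost deterministically, its price would have to be close to $1$, and its buyers would be overpaying.

\begin{lem}\label{lem:noisy}
There exists $\varepsilon>0$, depending only on $K,\Lambda,\kappa$, such that every open good is $\varepsilon$-noisy.
\end{lem}

\pf Let $\varepsilon\le\gamma/2$, with $\gamma$ from Theorem \ref{thm:volume}. Let $F\subseteq\cK$ be the set of $\varepsilon$-noisy goods, and suppose that $F\neq\cK$.

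For $k\in\cK\setminus F$, let $S_k'$ consist of the sellers of $k$ who sell with probability at least $\frac12$. The other sellers of $k$ sell fewer than $\varepsilon n$ units in expectation, so $|S_k'|\ge\gamma n/2$. Also, the expected number of members of $S_k'$ who keep their units is less than $\varepsilon n$. Except with negligible probability, at least $\sqrt\varepsilon\,\gamma n/(4\Lambda)$ members have cost at least $1-\sqrt\varepsilon$. By Markov's inequality, one of them sells with probability at least $1-C\sqrt\varepsilon-\nu_n$. Lemma \ref{lem:noloss} then gives, for large $n$,
\begin{equation}\label{eq:nearone}
\E(1-p_k)\le C\sqrt\varepsilon.
\end{equation}

For every buyer, $V_i^F\ge0$, so almost surely
\[
V_i^F(p)-u_i(x_i,p)\ge\sum_{k\in\cK\setminus F}(p_k-v_i(k))1_{\{x_i=k\}}.
\]
Summing (\ref{eq:crude}) over buyers and using (\ref{eq:nearone}), we obtain
\begin{equation}\label{eq:overpay}
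\sum_{k\in\cK\setminus F}\ \sum_{i\in B}\E\left((1-v_i(k))1_{\{x_i=k\}}\right)\le n\E\Delta_F+1+C\sqrt\varepsilon\,n.
\end{equation}
In expectation, at least $\gamma n$ buyers hold any given open good $k$, while at most $\gamma n/2$ buyers have $v_i(k)>1-\gamma/(2\Lambda)$. The left-hand side of (\ref{eq:overpay}) is therefore at least $\gamma^2n/(4\Lambda)$.

By Lemma \ref{lem:coupling}(iii), $\E\Delta_F^2\le2K^2/M+\nu_n$ for every fixed $M$. Choosing $\varepsilon$ small and $M$ large makes the right-hand side of (\ref{eq:overpay}) smaller than $\gamma^2n/(4\Lambda)$ for large $n$, a contradiction.\qed

\subsection{Local strong convexity}\label{sec:convex}

From now on, assume that $\cK\neq\emptyset$ and apply Lemma \ref{lem:coupling} with $F=\cK$. Primes refer to the profile $\omega'$. It is important that the constants $c,C$ below do not depend on $M$. For a buyer $i$, define the second difference
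\[
g_i(q,q')=V_i(q)+V_i(q')-2V_i\left(\frac{q+q'}2\right)\ge0.
\]
For fixed prices, the argument of \citet[Lemma 4.1]{ZhRy23} suggests that its mean is at least quadratic in $|q-q'|$. Our prices depend on the buyer's own type, which costs an error of order $\E\Delta^2$.

\begin{lem}\label{lem:convex}
For every buyer $i$,
\[
\E|p-p'|^2\le C\left(\E g_i(p,p')+\E\Delta^2\right)+\nu_n.
\]
\end{lem}

\pf Let $t,t'$ be the prices that result when the report of $i$ is replaced by zero in $b,b'$. Put $D=|t-t'|$, and let $\Theta$ be the sum of the diameters of $Q_i(b)$ and $Q_i(b')$ with respect to $|\cdot|$. By Lemma \ref{lem:coupling}(i), the triple $(t,t',\Theta)$ is independent of $v_i$. We also have
\begin{equation}\label{eq:theta}
|p-t|+|p'-t'|\le\Theta,\qquad\E\Theta^2\le6\,\E\Delta^2+\nu_n,
\end{equation}
where the second bound uses Lemma \ref{lem:coupling}(ii).

Let $\delta=\gamma/(8\Lambda^2)$. Let $E$ be the event that $D\ge16\Theta$ and $\min\{t_l,t_l'\}\ge\delta/2$ for all $l\in\cK$. Condition on a value of $(t,t',\Theta)$ in $E$, and choose $k\in\cK$ with $|t_k-t_k'|=D$. With probability at least $\Lambda^{-1}(\delta/2)^{K-1}D/2$, the value $v_i(k)$ lies in the middle half of the interval between $t_k$ and $t_k'$, and $v_i(l)\le\delta/2$ for all $l\neq k$.

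For such a type, $V_i(q)=\max\{v_i(k)-q_k,0\}$ on the segment from $t$ to $t'$, which gives $g_i(t,t')\ge D/4$. Since $V_i$ is $1$-Lipschitz, $g_i(p,p')\ge D/4-2\Theta\ge D/8$. Thus
\[
\E\left(D^21_E\right)\le C\,\E g_i(p,p').
\]

By Theorem \ref{thm:volume}, Lemma \ref{lem:noloss} and Lemma \ref{lem:coupling}(ii), except with negligible probability all coordinates of $p$ and $p'$ in $\cK$ are at least $\delta$. If this holds and $E$ fails, then $D<16\Theta$ or $\Theta\ge\delta/2$. In both cases $D\le C\Theta$. The result now follows from (\ref{eq:theta}) and $|p-p'|\le D+\Theta$.\qed

\subsection{Proof of Theorem \ref{thm:rate}}\label{sec:final}

The theorem is trivial if $\cK=\emptyset$. Bounded values of $n$ are covered by enlarging $C$, so we take $n$ large.

Let $d=p-p'$ and $s=(p+p')/2$. By absolute continuity, almost surely $x'$ also trades only open goods. For a buyer $i$, we therefore have $v_i(x_i)\le V_i(s)+s_{x_i}$ and $v_i(x_i')\le V_i(s)+s_{x_i'}$. Substituting these bounds into the definitions of $r_i$ and $r_i'$ gives
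\begin{equation}\label{eq:gr}
g_i(p,p')\le r_i+r_i'+\tfrac12\left(d_{x_i'}-d_{x_i}\right).
\end{equation}
By (\ref{eq:supply}), the differences $d_{x_i'}-d_{x_i}$ sum to zero over all traders. By Lemma \ref{lem:rp}, the difference is nonnegative for every trader whose report is unchanged. It is at least $-|d|$ for each of the at most $6MK$ redrawn sellers. Its sum over the buyers is thus at most $6MK|d|$.

We sum (\ref{eq:gr}) over the buyers and apply Lemma \ref{lem:coupling}(ii) to $\sum_{i\in B}r_i/(2n)$, obtaining
\[
\sum_{i\in B}\E g_i(p,p')\le3R+3MK\,\E|d|+\nu_n.
\]
Together with Lemma \ref{lem:convex} and (\ref{eq:fine}), this yields
\[
n\E|d|^2\le C\left(n\E\Delta^2+M\,\E|d|+\frac1n\right)+\nu_n.
\]
Since $CM|d|\le\frac n2|d|^2+\frac{C^2M^2}{2n}$, there is a constant $C_1$, not depending on $M$, such that for large $n$
\begin{equation}\label{eq:upper}
\E|p-p'|^2\le C_1\left(\E\Delta^2+\frac{M^2}{n^2}\right).
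\end{equation}

Now fix an integer $M\ge4K^2C_1$. Combining (\ref{eq:upper}) with Lemma \ref{lem:coupling}(iii) gives
\[
M\,\E\Delta^2\le\frac M2\left(\E\Delta^2+\frac{M^2}{n^2}\right)+\nu_n,
\]
whence $\E\Delta^2\le M^2/n^2+\nu_n$. This is the second bound of the theorem. The first follows from (\ref{eq:lossR}) and (\ref{eq:fine}).\qed

\section{Conclusion}\label{sec:conc}

We have shown that heterogeneous goods and multidimensional private information do not slow the convergence of the double auction. Unless the market for some good shuts down completely, every equilibrium loses a fraction of order $1/n^2$ of the gains from trade, and no unsubsidized mechanism does better. The proof never describes equilibrium strategies. It uses only a few deviations, the curvature of true demand, and the randomness that equilibrium play necessarily contains.

The restriction $\kappa<1$ was used once, in Lemma \ref{lem:gap}, to bound the costs of sellers with low asks. If no seller asks less than $\lfloor v_i(k)\rfloor$, that step holds for every $\kappa\in[0,1]$ with the cost threshold $\frac34$. For such equilibria, Theorems \ref{thm:volume} and \ref{thm:rate} therefore also cover the buyer's bid rule $\kappa=1$.

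Several questions remain. Our rate bounds allow a continuum of bids, but we have proved existence of an equilibrium with all goods open only for finite grids. Our constants grow quickly with $K$, and the correct dependence is unknown. Finally, it would be valuable to extend the results to correlated types and to multi-unit demand with gross substitutes.

\section{Appendix: additional technical lemmas}

The following two results concern independent random variables and do not involve the auction.

\begin{lem}\label{lem:bern}
Let $Z$ be a finite sum of independent Bernoulli variables with means at most $1-\theta$, where $0<\theta\le\frac15$. Then $\Prob(Z=z)\le1-\theta$ for every $z\ge1$.
\end{lem}

\pf Adding an independent variable cannot increase the largest atom of a distribution. If some summand has mean at least $\theta$, both of its atoms are at most $1-\theta$, and we are done. If $\E Z\le\frac12$, then $\Prob(Z\ge1)\le\frac12$. In the remaining case, some partial sum $Z'$ has mean in $(0.3,0.5]$. Then $\Prob(Z'=0)\le e^{-0.3}<\frac45$ and $\Prob(Z'\ge1)\le\frac12$, so every atom of $Z$ is at most $\frac45$.\qed

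\medskip
The second lemma uses the Loomis--Whitney inequality for product measures, a special case of the main inequality of \cite{Fi92}. If $\xi_1,\dots,\xi_r$ are independent and each event $E_j$ is determined by the variables other than $\xi_j$, then
\begin{equation}\label{eq:lw}
\Prob\left(E_1\cap\dots\cap E_r\right)^{r-1}\le\prod_{j=1}^r\Prob(E_j).
\end{equation}

\begin{lem}\label{lem:finner}
Let $\beta\in(0,1]$ and $N\ge4/\beta$. Let $f$ be a function of $N$ independent variables, with values in $\{0,\dots,N\}$, that changes by at most one when one variable is changed. If $\E f\ge\beta N\,\Prob(f\ge1)>0$, then $\E f\ge\beta'N$ for some $\beta'>0$ depending only on $\beta$.
\end{lem}

\pf Let $\pi=\Prob(f\ge1)$, and let $r$ be the smallest integer with $r\ge4/\beta$. Split the variables into $r$ blocks, each of size at most $N/r+1\le\beta N/2$. Let $E=\{f>\beta N/2\}$, and let $E_j$ be the event that $E$ has positive conditional probability given the variables outside block $j$.

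Up to a null set, $E\subseteq E_j$. Also $E_j\subseteq\{f\ge1\}$, because changing one block changes $f$ by at most $\beta N/2$. By (\ref{eq:lw}), $\Prob(E)\le\pi^{r/(r-1)}$. Hence
\[
\beta N\pi\le\E f\le\frac{\beta N}2\pi+N\pi^{r/(r-1)}.
\]
Since $\pi>0$, this gives $\pi\ge(\beta/2)^{r-1}$, and we may take $\beta'=\beta(\beta/2)^{r-1}$.\qed

\section{Appendix: proofs}

\subsection{Proof of Proposition \ref{prop:exist}}

As in \cite{JaSw05}, we perturb the game so that trade must occur and then remove the perturbation. A strategy is a measurable map from types to distributions on the finite set of reports. With the weak$^*$ topology of $L^\infty$, the strategies of each trader form a compact, convex, metrizable set.

Consider the game of Section \ref{sec:volume} with parameter $\rho$. By independence, the ex ante payoff of a strategic trader is a finite sum, over report profiles, of products of continuous affine functionals of the individual strategies. It is thus affine in the trader's own strategy and jointly continuous in all strategies and $\rho$. The same continuity holds for each $\E T_k$. A game with compact convex strategy sets and continuous payoffs that are affine in the player's own strategy has an equilibrium, by the fixed point theorem of \cite{Gl52}. An ex ante best response is also a best response for almost every type.

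If $\rho>0$, every good $k$ is open. Indeed, with positive probability some sincere seller of $k$ has cost below $0.1$, and some sincere buyer values $k$ above $0.9$ and all other goods below $0.1$. If $k$ were then untraded, we would have $p_k<0.1$, and this buyer would demand only $k$, a contradiction.

Theorem \ref{thm:volume} was proved for all $\rho\le\frac12$ with the same constants, so $\E T_k\ge\gamma n$ for all $k$. Let $\rho\to0$ along a sequence on which the equilibria converge. By continuity, the limit is an equilibrium of the original auction with $\E T_k\ge\gamma n$ for all $k$.\qed

\subsection{Proof of Corollary \ref{cor:main}}

Define the \textit{margin} of trader $i$ by
\[
\sigma_i=W^*-\max\{W(\tilde x):\tilde x\text{ is feasible and }\tilde x_i\neq x_i^*\}.
\]
Let $W_{-i}(y)$ be the largest total value of the other traders when $i$ holds $y$. Then $\sigma_i$ is the difference between the two largest of the numbers $v_i(y)+W_{-i}(y)$, $y\in A_i$. Since $W_{-i}$ is independent of $v_i$, there is a constant $C_2$ with
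\begin{equation}\label{eq:margin}
\Prob(\sigma_i\le a)\le C_2a\qquad\text{for all } a\ge0.
\end{equation}

Let $x$ be any random feasible allocation, and put $\pi_i=\Prob(x_i\neq x_i^*)$. Split the difference between $x^*$ and $x$ into cycles. The losses from switching the cycles add up to $W^*-W(x)$, and the loss from each cycle is at least the margin of each of its at most $K+1$ traders. Hence
\[
W^*-W(x)\ge\frac1{K+1}\sum_i\sigma_i1_{\{x_i\neq x_i^*\}}.
\]
Applying (\ref{eq:margin}) with $a=\pi_i/(2C_2)$ shows that the $i$th term of the sum has mean at least $\pi_i^2/(4C_2)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:misalloc}
\E\left(W^*-W(x)\right)\ge\frac cn\left(\sum_i\pi_i\right)^2.
\end{equation}

The second claim of the corollary follows from (\ref{eq:misalloc}) and Theorem \ref{thm:rate}. The first follows from Theorem \ref{thm:rate} and the bound $\E W^*\ge cn$, which is obtained by matching buyers with $v_i(1)\ge0.9$ to sellers of good $1$ with cost at most $\frac12$.\qed

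\subsection{Proof of Theorem \ref{thm:lower}}

Following the approach of \cite{Wi99}, we compare the mechanism with the Vickrey--Clarke--Groves (VCG) mechanism. The latter is truthful, selects $x^*$, and gives trader $i$ the payoff
\[
u_i^*=W^*-\max\{W(\tilde x):\tilde x\text{ is feasible and }\tilde x_i=e_i\}.
\]
We show that its expected deficit is bounded away from zero, and that removing the deficit requires misallocating a nonvanishing number of traders. In this proof, $T_k$ and $p^\pm$ refer to the truthful profile $v$.

\textit{Step 1: volumes and prices.} If $p_k^-\le\frac12$, every buyer who values $k$ at least $0.9$ and all other goods at most $0.1$ holds $k$. If $p_k^->\frac12$, every seller of $k$ with cost at most $\frac12$ sells. Thus $T_k\ge cn$ for all $k$, except with negligible probability. For a small constant $\delta>0$, fewer than $cn$ sellers of $k$ have cost below $\delta$, again except with negligible probability, and then $p_k^-\ge\delta$. These statements rest only on counts of independent types. They therefore remain true conditionally on the type of any one trader.

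\textit{Step 2: the deficit.} For $q\in\cP(v)$ and feasible $\tilde x$ with $\tilde x_i=e_i$, we have
\[
W(\tilde x)=\sum_{j\neq i}u_j(\tilde x_j,q)\le W^*-u_i(x_i^*,q).
\]
Thus $u_i^*\ge u_i(x_i^*,q)$. Taking $q=p^-$ for buyers and $q=p^+$ for sellers gives
\begin{equation}\label{eq:deficit}
\sum_iu_i^*-W^*\ge\sum_kT_k\left(p_k^+-p_k^-\right).
\end{equation}

Let $a=1/(2C_2N)$. By (\ref{eq:margin}), all margins exceed $a$ with probability at least $\frac12$. On this event, add $a/(K+1)$ to $v_i(y)$ for every $i$ and every $y\neq x_i^*$. The allocation $x^*$ remains optimal, because each cycle loses more than $a$ and gains at most $a$ from the additions. By duality, some $q\in\mathbb{R}^K$ satisfies all the inequalities (\ref{eq:support}) for $v$ and $x^*$ with slack $a/(K+1)$.

Raising the prices of all goods by $a/(K+1)$ then gives a second supporting vector. When every good is traded, both vectors lie in $[0,1]^K$, so $p_k^+-p_k^-\ge a/(K+1)$ for all $k$. By Step 1 and (\ref{eq:deficit}),
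\begin{equation}\label{eq:deficit2}
\sum_i\E u_i^*-\E W^*\ge c.
\end{equation}

\textit{Step 3: information rents.} Consider an admissible mechanism with allocation $x$, and let $\pi_i=\Prob(x_i\neq x_i^*)$. Let $\Psi_i(z)$ and $\Psi_i^*(z)$ be the expected payoffs of type $z$ in this mechanism and in the VCG mechanism. The VCG payoff is zero for a buyer of type $0$ and for a seller of cost $1$, since undoing such a trader's trade does not reduce $W$.

For a buyer, let $\xi_i(z)\in[0,1]^K$ be the vector of probabilities of receiving each good. Incentive compatibility makes $\Psi_i$ convex with subgradient $\xi_i$, so
\[
\Psi_i(z)=\Psi_i(0)+\int_0^1z^\top\xi_i(sz)\,ds.
\]
The analogous formula holds for $\Psi_i^*$. Let $\varphi_i(z)=\Prob(x_i\neq x_i^*,\ x_i^*\neq0\mid v_i=z)$. Since $\Psi_i(0)\ge0=\Psi_i^*(0)$, subtracting the two formulas gives $\Psi_i^*(z)-\Psi_i(z)\le\int_0^1\varphi_i(sz)\,ds$.

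For $s<\delta$, the integrand is negligible by Step 1. For $s\ge\delta$, a change of variables gives $\int_{[0,1]^K}\varphi_i(sz)\,dz\le\delta^{-K}\Lambda\pi_i$. Therefore
\begin{equation}\label{eq:rent}
\E\left(\Psi_i^*(v_i)-\Psi_i(v_i)\right)\le C\pi_i+\nu_n.
\end{equation}
For a seller, the corresponding formula is $\Psi_i(z)=\Psi_i(1)+\int_z^1\Prob(x_i=0\mid v_i=s)\,ds$. It gives $\Psi_i^*(z)-\Psi_i(z)\le\Lambda\pi_i$, so (\ref{eq:rent}) holds for sellers as well.

The mechanism has no expected deficit, so $\sum_i\E\Psi_i(v_i)\le\E W(x)\le\E W^*$. Summing (\ref{eq:rent}) over $i$ and using (\ref{eq:deficit2}), we find that $\sum_i\pi_i\ge c$ for large $n$. The theorem follows from (\ref{eq:misalloc}).\qed

\end{document}
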